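\documentclass{article}
\usepackage{amsmath,amssymb}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Diag}{\operatorname{Diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\claim}[2]{\medskip\noindent{\bf #1.} {\em #2}\medskip}

\begin{document}
\title{Random matrix statistics for unitary transfer matrices\\
of binary graphs with time reversal symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Periodic orbit sums for de Bruijn graphs with up to 32 vertices led Tanner to
suggest that, in the presence of time reversal symmetry, the form factor tends
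to that of the Gaussian orthogonal ensemble (GOE). This is proved here for phases
drawn uniformly subject to unitarity and the symmetry. On the scale of the mean
spacing the eigenphases converge to the GOE bulk process. The time averaged form
factor of an individual transfer matrix converges to the GOE result at all times,
before and after the Heisenberg time. The main step is to close the bonds of the
graph one by one and to control the scattering matrix between the remaining ones.
This leads to Gaussian eigenvector amplitudes, and from there to the loop
equations of the GOE.
\end{abstract}

\section{Introduction}

The eigenvalues of a wave system with chaotic classical dynamics are expected to
follow random matrix theory (RMT), with an ensemble determined by the symmetries
alone (Bohigas et al (1984)). Quantum graphs (Kottos and Smilansky (1997)) are a
natural place to look for a proof, since their time evolution is a finite unitary
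matrix. Tanner (2000) carried the model over to directed graphs and singled out
the binary graphs, which have two incoming and two outgoing edges at each vertex.
He wrote their form factor as a sum over correlated pairs of periodic orbits and
evaluated it for de Bruijn graphs with up to 32 vertices. When each edge has the
same length as its mirror image, the values move towards the form factor of the
Gaussian orthogonal ensemble (GOE). The sum consists of exponentially large terms
of both signs, and its limit was left open.

Later work falls into three groups.
\begin{itemize}
\item[a)] On binary graphs, the sizes of the degeneracy classes have been analysed
by Gutkin and Osipov (2013) and the characteristic polynomial by Harrison and
Hudgins (2022). For quantum graphs in general, families of orbit pairs give the
first orders of the GOE form factor (Berkolaiko et al (2003)), and supersymmetry
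gives the full correlation functions (Gnutzmann and Altland (2004), Pluha\v{r} and
Weidenm\"uller (2014)). These derivations do not rigorously control the omitted
terms. Universality under a mixing condition (Tanner (2001)) is listed as a
conjecture in the review by Berkolaiko and Gnutzmann (2026).
\item[b)] Maltsev and Osman (2026) treat mesoscopic linear statistics rigorously,
when either the graph or its scattering matrix is random.
\item[c)] For Hermitian matrices, GOE statistics have been obtained on random
regular graphs of fixed degree (OpenAI (2026a), He et al (2026)), also with weak
disorder (OpenAI (2026b)), and for the Anderson model on large tori with
vanishing disorder (Yang and Yin (2026)).
\end{itemize}
None of the rigorous results covers Tanner's model. Its graph is deterministic and
its disorder is not weak. Viewed as an undirected graph it has short cycles
everywhere, and half of the singular values of its classical transfer matrix equal
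one. The symmetry moreover ties together phases in distant parts of the graph.

In the following I will prove GOE statistics for this model, without resumming
periodic orbits. The result is stated in section~\ref{sec:model}. In
section~\ref{sec:close} the bonds are closed in random order, and the inverse of
an associated classical Laplacian is shown to be nearly a martingale. Random
elimination has been analysed with matrix martingales by Kyng and Sachdeva (2016)
and Cohen et al (2018). The idea of following such an inverse together with fourth
moments of the amplitudes appears, for a Brownian flow, in Yang and Yin (2026), who
attribute it to an OpenAI preprint on the Anderson model. The starting point of
the elimination is constructed in the appendix by a colouring argument in the
manner of Linial (1992).

Section~\ref{sec:vectors} shows that eigenvectors are equidistributed, by the time
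averaging familiar from quantum ergodicity (Berkolaiko et al (2007)), and then that
they are Gaussian, by an entropy count in the spirit of Backhausz and Szegedy
(2019). In section~\ref{sec:loop} this is turned into loop equations, which
characterise the GOE by a theorem of Bourgade and Huang (2026). Gaussian weights
are linked to the sine processes in Najnudel and Vir\'ag (2021), and Gaussian
eigenvectors are also the route to the GOE in OpenAI (2026a,b).

\section{Binary graphs and time reversal symmetry}\label{sec:model}

\subsection{The ensemble and notation}

The vertices of the de Bruijn graph are the $N=2^k$ binary words
$v=v_1\ldots v_k$. For each word $w$ of length $k-1$ and digits $x,y$ there is an
edge $xwy$ from $xw$ to $wy$. The word $v$ read backwards is denoted $\bar v$. The
transfer matrix $T$ has the entry $2^{-1/2}e^{iL_e}$ for each edge $e$; its columns
will be labelled by the initial vertex. Unitarity and time reversal symmetry in
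the sense of Tanner (2000) are the conditions
\begin{equation}\label{eq:constraints}
L_{0w0}+L_{1w1}-L_{0w1}-L_{1w0}=\pi,\qquad L_e=L_{\bar e}\pmod{2\pi}.
\end{equation}
The solutions form a coset of a compact group, and $T$ is drawn from its invariant
probability measure.

The solutions are exactly the lengths
$L_{xwy}=\pi xy+\varphi(xw)+\varphi(y\bar w)$ with arbitrary $\varphi$. Indeed,
(\ref{eq:constraints}) makes $L_{xwy}-\pi xy$ the sum of a function of $x$ and a
function of $y$, and for $w=\bar w$ the two functions can be taken equal.
Independent uniform $\varphi(v)$ thus produce the invariant measure. A diagonal
unitary matrix conjugates $T$ to
\begin{equation}\label{eq:U}
U=SD,\qquad S_{wy,xw}=2^{-1/2}(-1)^{xy},\qquad
D_v=e^{i\varphi(v)+i\varphi(\bar v)},
\end{equation}
with $D$ diagonal. I call the set $\{v,\bar v\}$ a {\em bond}. The matrix $D$ is
constant on each bond, and its values on different bonds are independent and
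uniform. Note that $S_{av}=S_{\bar v\bar a}$.

Let $\psi_\alpha$ be orthonormal eigenvectors of $U$ with eigenvalues
$\lambda_\alpha=e^{i\theta_\alpha}$. A star denotes the adjoint or the complex
conjugate, $\|\cdot\|$ the Euclidean or operator norm, and $\|\cdot\|_2$ the
Hilbert--Schmidt norm. For a set $W$ of vertices, $1_W$ is the projection onto
$\mathbb C^W$. The letters $c,C$ stand for positive constants and $o(1)$ refers to
$k\to\infty$.

\subsection{The main result}

Put $x_\alpha=N\theta_\alpha/2$ and let $\Xi_N$ consist of the points
$x_\alpha+\pi Nj$, $j\in\mathbb Z$. The mean spacing is $\pi$. The form factor is
$K(n)=|\Tr T^n|^2/N$, to be compared with
\[
K_{\rm GOE}(\tau)=\begin{cases}2\tau-\tau\log(1+2\tau),&0\le\tau\le1,\\[2pt]
2-\tau\log\dfrac{2\tau+1}{2\tau-1},&\tau\ge1.\end{cases}
\]

\claim{Theorem}{Let $k\to\infty$.

{\rm(a)} The process $\Xi_N$ converges in distribution to the GOE bulk process
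${\rm Sine}_1$ of density $1/\pi$, and all its correlation functions converge
weakly.

{\rm(b)} For every $\tau>0$ and $\Delta\tau>0$,
\[
\E\,\Bigl|\frac1{N\Delta\tau}\sum_{\tau\le n/N\le\tau+\Delta\tau}K(n)
-\frac1{\Delta\tau}\int_\tau^{\tau+\Delta\tau}K_{\rm GOE}(\tau')\,d\tau'\Bigr|
\longrightarrow0 .
\]}

The expectation in (b) stands outside the modulus, so the statement concerns
individual matrices. It also covers Tanner's periodic orbit sum. A pair of orbits
survives the ensemble average precisely when (\ref{eq:constraints}) fixes its
length difference, so the sum over correlated pairs equals $\E K(n)$.

\subsection{Averaging over phases}

Let $W$ be a union of bonds and multiply the phases on $W$ by a common factor
$e^{it}$. For $n\ge1$ the block $(U^n)_{WW}$ is a polynomial in $e^{it}$ without
constant term. The $t$--average of the spectral measure of $U$, compressed to $W$,
is therefore $1_W\,d\lambda$, where $d\lambda$ is the normalised measure on the
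circle. Hence
\begin{equation}\label{eq:average}
\E\sum_\alpha\langle\psi_\alpha,\Phi(\lambda_\alpha)\psi_\alpha\rangle
=\int\E\Tr\Phi(\lambda)\,d\lambda
\end{equation}
for any non-negative matrix function $\Phi$ on $\mathbb C^W$ which may depend on
the phases but is unchanged by this rotation.

Let $I$ be an arc of normalised length $|I|=O(1/N)$, containing $n_I$ eigenvalues.
Resampling the phase of one bond $B$ is a perturbation of rank at most two and
changes $n_I$ by at most two. Using the resampled count in (\ref{eq:average}) gives
\begin{equation}\label{eq:count}
\E\Bigl[n_I^p\sum_{\lambda_\alpha\in I}\|1_B\psi_\alpha\|^2\Bigr]
\le|B|\,|I|\,\E(n_I+2)^p .
\end{equation}
Summation over $B$ and induction on $p$ show that all moments of $n_I$ are bounded
uniformly in $N$. This is the argument of Combes et al (2009).

\section{Scattering between open bonds}\label{sec:close}

\subsection{The first return matrix}

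Let $W$ be a union of bonds, called {\em open}, and let the index $c$ denote its
complement. The amplitudes for a first return to $W$ form the matrix
\begin{equation}\label{eq:R}
R=S_{WW}+S_{Wc}D_c(1-S_{cc}D_c)^{-1}S_{cW}.
\end{equation}
It exists almost surely, is unitary, and does not involve the phases on $W$.
Suppose that $W$ consists of $m$ bonds of two vertices each. Write $R_{AB}$ for the
$2\times2$ blocks and put
\[
r_{AB}=\|R_{AB}\|_2,\qquad\Lambda=\max_{A,B}r_{AB}.
\]
The classical dynamics acts on block diagonal matrices $X$, with the
Hilbert--Schmidt scalar product, by
\[
\cB(X)=\Diag(RXR^*),
\]
where $\Diag$ keeps the diagonal blocks. The off-diagonal entries within a block
record the interference between a word and its mirror image. The operator $\cB$ is
a contraction, and both $\cB$ and $\cB^*$ fix the identity matrix. Let $\Pi$ be the
projection onto traceless matrices and $\gamma=\|\cB\Pi\|$. The doubly stochastic
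matrix $(r_{AB}^2/2)$ is the compression of $\cB$ to blockwise scalar matrices, so
its norm on vectors of mean zero is at most $\gamma$.

When $1-\cB$ is invertible on traceless matrices, denote the inverse, extended by
zero, by $\cG$, and put $\cM=\cG-\Pi=\cG\cB$. Since $\cB\Pi=(1-\cB)\cM$, one has
$\gamma\le2\|\cM\|$.

For a word $u$ of length $k-d$, the {\em cell} $g(u)$ is the set of the $2^d$
vertices ending in $u$. The aim of this section is to show that scattering is well
spread and mixing even when only a bounded number of bonds is open.

\claim{Proposition 1}{Fix $d$. For all but a fraction $o(1)$ of the pairs $u,u'$
there is a random union $W$ of $2^{d+2}$ bonds of two vertices, independent of the
phases and containing $g(u)$ and $g(u')$, such that
$\E(\gamma+\Lambda)\le\varepsilon_d+o(1)$ uniformly in the pair. Here
$\varepsilon_d\to0$ as $d\to\infty$.}

The starting point is provided by the following lemma, proved in the appendix.

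\claim{Lemma}{Fix $d$ and put $\ell=\lfloor k^{1/20}\rfloor$. For all but a
fraction $o(1)$ of the pairs $u,u'$, the vertices of $g(u)\cup g(u')$ lie in
$2^{d+1}$ different bonds, and there is a union $W_0$ of bonds of two vertices
which contains them and for which
\[
\Lambda^2\le C2^{-\ell},\qquad\|\cG\|\le Ck^2
\]
for every choice of the phases.}

\subsection{Closing the bonds one by one}

Mark the $m_*=2^{d+1}$ bonds meeting the two cells. Close the other bonds of $W_0$
in uniformly random order until $2m_*$ bonds are left. Closing a bond $J$ with
phase $\xi$ replaces $R$ by
\begin{equation}\label{eq:step}
R'=R_{oo}+Z,\qquad Z=\xi R_{oJ}(1-\xi R_{JJ})^{-1}R_{Jo},
\end{equation}
where $o$ denotes the bonds which stay open. Given the past, $J$ takes each value
with probability at most $2/m$, and $\xi$ is uniform and independent of $J$. Write
$\E'$ for the average over both. The mean of $Z$ over $\xi$ vanishes.

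Let $q_A=\sum_Br_{AB}^4$, and let $q$ be the largest of these row sums and of the
corresponding column sums. With $m_0$ the number of bonds in $W_0$, put
\[
\epsilon=2^{-\ell/2},\qquad\omega=\omega_m=\epsilon+1/m,\qquad
m_1=\lceil m_0/k^{10}\rceil .
\]
Since $\sum_Br_{AB}^2=2$, one has $c\epsilon^{-2}\le m_0\le2^k$. For $m\ge m_1$ it
follows that $\omega\le2\epsilon$, which is smaller than any power of $1/k$. Take
$d$ large and then $k$ large, so that $\omega$ is always small. I will show that,
with probability tending to one in this order of limits, at every stage
\begin{equation}\label{eq:boot}
\Lambda^2\le\omega^{4/5},\qquad q\le\omega^{9/10},\qquad
\|\cM\|\le\begin{cases}k^3,&m>m_1,\\k^{-2}+\omega^{1/4},&m\le m_1.\end{cases}
\end{equation}
As $\gamma$ and $\Lambda$ are bounded, the last stage then gives Proposition 1.
The bounds hold at $m_0$ by the Lemma. Stop the process as soon as one of them
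fails, so that they may be assumed before each step. In particular
$\|Z_{AB}\|_2\le2r_{AJ}r_{JB}$.

Fluctuations are controlled by the matrix Freedman inequality (Tropp (2011a)).
Suppose a martingale of $n\times n$ matrices has differences of norm at most
$\sigma$, and both predictable quadratic variations have norm at most $\sigma^2$.
Then its norm ever exceeds $\sigma t$ with probability at most
$2n\exp(-t^2/(2+2t/3))$. Call martingale differences $X$ {\em of order $a$} if
\[
\|X\|\le C\omega^a,\qquad\|\E'XX^*\|+\|\E'X^*X\|\le C\omega^{2a}/m .
\]
Apply the inequality on each dyadic range of $m$ separately, with $t=\log^2m$. In
each range there will be $O(m^2)$ martingales of size $O(m)$, so the total failure
probability tends to zero as $m_*\to\infty$. Otherwise, the sum of the differences
from $m_0$ down to $m$ has norm at most
\begin{equation}\label{eq:noise}
C\bigl(k^3\epsilon^a+m^{-a}\log^2m\bigr)\le\omega_m^{a-1/100}.
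\end{equation}
The same bound holds for the sum $\sum_{m<j\le m_0}\omega_j^a/j$.

\medskip\noindent\underline{The entries}:
One has $\|Z_{AB}\|_2\le2\Lambda^2$ and, by Cauchy--Schwarz,
$\E'\|Z_{AB}\|_2^2\le Cq/m$. These differences are of order $9/20$. Hence
$r_{AB}\le C\epsilon+\omega^{11/25}<\omega^{2/5}$, which is the first bound in
(\ref{eq:boot}).

\medskip\noindent\underline{The fourth moments}:
Expanding the fourth power gives $q_A'\le q_A+X_1+X_2$, where
\[
X_1=4\Re\sum_{B\ne J}r_{AB}^2\Tr(Z_{AB}R_{AB}^*),\qquad
X_2=C\sum_B\bigl(r_{AB}^2r_{AJ}^2r_{JB}^2+r_{AJ}^4r_{JB}^4\bigr).
\]
Let $f$ be the matrix with two columns and blocks $f_B=r_{AB}^2R_{AB}^*$, so that
$\|f\|_2^2\le\Lambda^2q$. By (\ref{eq:step}),
$|X_1|\le C\Lambda(\|(Rf)_J\|_2+\|f_J\|_2)$. Unitarity now gives
$|X_1|\le C\Lambda^2q^{1/2}$ and $\E'X_1^2\le C\Lambda^4q/m$, while $\E'X_1=0$.
Further, $0\le X_2\le C\Lambda^2q$, and the bound $\gamma$ for the matrix
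$(r_{AB}^2/2)$ gives
\[
\E'X_2\le\frac Cm\Bigl(\frac1m+\gamma q_A+q^2\Bigr).
\]
Both $X_1$ and $X_2-\E'X_2$ are therefore of order $5/4$, and
\begin{equation}\label{eq:q}
q_A(m)\le C\epsilon^2+\frac Cm+\omega_m^{6/5}
+C\sum_{m<j\le m_0}\frac{\gamma_j\,q_A(j)}j .
\end{equation}
For $m\ge m_1$ use $\gamma_j\le1$. Gronwall's inequality then costs a factor
$(m_0/m_1)^C\le k^{10C}$ and gives $q_A\le\epsilon$. For $m<m_1$ the terms with
$j>m_1$ contribute $O(\epsilon\log k)$. In the other terms
$\gamma_j\le2k^{-2}+2\omega_j^{1/4}$, and they contribute
$O(k^{-1}\omega_m^{9/10}+\omega_m^{11/10})$. So $q_A\le\omega^{9/10}$ in both cases.
Columns are treated in the same way.

\medskip\noindent\underline{The classical operator}:
Let primes refer to the next stage. Expanding $Z$ in powers of $\xi$ gives the
exact identity
\[
\E_\xi\cB'=\cB_{oo}+\cB_{oJ}(1-\cB_{JJ})^{-1}\cB_{Jo}.
\]
Thus $1-\E_\xi\cB'$ is a Schur complement of $1-\cB$. Its inverse on traceless
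matrices is $\Pi'\cG\Pi'$, as one sees by solving $(1-\cB)Y=X$ with $X_J=0$ and
eliminating $Y_J$.

The fluctuation $\delta=\cB'-\E_\xi\cB'$ satisfies $\delta=\Pi'\delta\Pi'$. Every
term of $\delta(X)$ contains $Z$ or $Z^*$. In its $A$--th block, bound the outer
factor $R_{AJ}$ by $\Lambda$, and sum the remaining factors over $A$ using
$\|R_{oo}\|\le1$ and $\|Z\|\le2$. This gives
\[
\|\delta(X)\|_2^2\le C\Lambda^2\sum_Br_{JB}^2\|X_B\|_2^2,
\]
and likewise for $\delta^*$ with $r_{BJ}$ in place of $r_{JB}$. Consequently
\begin{equation}\label{eq:delta}
\|\delta\|\le C\Lambda^2,\qquad
\|\E'\delta^*\delta\|+\|\E'\delta\delta^*\|\le C\Lambda^2/m .
\end{equation}
Put $\kappa=1+\|\cM\|$. In both ranges of $m$ one has $\kappa\le\omega^{-1/100}$,
so $\kappa\|\delta\|\le1/2$. Hence $\cG'$ exists, $\|\cG'\|\le2\kappa$, and
\[
\cG'=\Pi'(\cG+\cJ)\Pi',\qquad\cJ=\cG\delta\cG+\cG\delta\cG'\delta\cG .
\]
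The first term of $\cJ$ has mean zero, so (\ref{eq:delta}) and Cauchy--Schwarz give
$\|\E'\cJ\|\le C\kappa^3\Lambda^2/m$. Writing
$\cJ=\cG\delta(1+\cG'\delta)\cG=\cG(1+\delta\cG')\delta\cG$ shows that
$\cJ-\E'\cJ$ is of order $2/5-2/100$. The projections $\Pi_m$ are nested, and
summing the steps yields
\begin{equation}\label{eq:M}
\|\cM_m\|\le\|\Pi_m\cM_{m_0}\Pi_m\|+\omega_m^{1/3}.
\end{equation}
This proves the last bound in (\ref{eq:boot}) for $m>m_1$.

For $m\le m_1$ it remains to exploit the restriction to a random subset. Let $p_J$
be the projection onto the block $J$, and consider the non-negative operators
$\cM_{m_0}p_J\cM_{m_0}^*$. Their sum has norm $O(k^4)$. Each has norm
$O(k^4\epsilon^2)$, because $\cM=\cG\cB$ and $\|\cB p_J\|^2\le q$. Now use the
matrix Chernoff bound (Tropp (2011b)). If non-negative $n\times n$ matrices of norm
at most $\sigma$ are sampled without replacement, and the mean of their sum has
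norm $\mu$, then the norm of the sum exceeds $t\ge6\mu$ with probability at most
$n2^{-t/\sigma}$. For the unmarked bonds open at stage $m_1$ one has
$\mu=O(k^{-6})$, so their sum has norm at most $k^{-5}$ with probability $1-o(1)$.
The marked bonds add $O(m_*k^4\epsilon^2)$. The first term in (\ref{eq:M}) is thus
at most $k^{-2}$ for all $m\le m_1$. This completes the proof of (\ref{eq:boot})
and of Proposition 1.

\section{Eigenvectors}\label{sec:vectors}

Fix an arc $I$ centred at $1$ with $N|I|$ constant, and let $\cE$ be the span of
the eigenvectors with $\lambda_\alpha\in I$. Constants may depend on $N|I|$.

\subsection{Equidistribution on cells}

Put $p_d(u,\psi)=N2^{-d}\|1_{g(u)}\psi\|^2$, and write $\langle\cdot\rangle_u$ for
the average over $u$.

\claim{Proposition 2}{
\[
\lim_{d\to\infty}\limsup_{k\to\infty}\;
\E\Bigl\langle\sup_{\psi\in\cE,\ \|\psi\|=1}|p_d(u,\psi)-1|\Bigr\rangle_u=0 .
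\]}

Let $\Sigma(u)$ be the matrix with entries
$N2^{-d}\langle\psi_\alpha,1_{g(u)}\psi_\beta\rangle$,
$\lambda_\alpha,\lambda_\beta\in I$. Its average over $u$ is the identity, and
$\E\Tr\Sigma(u)=N|I|$ by (\ref{eq:average}). It is therefore enough to bound
$\E\|\Sigma(u)-\Sigma(u')\|$ for the pairs in Proposition 1. Take $W$ from that
proposition and put $Q=1_{g(u)}-1_{g(u')}$.

\medskip\noindent\underline{Decay of correlations}:
Hold $W$ and $R$ fixed, write $D$ for $D_W$, and put $V=DR$. I claim that for
$n\ge1$
\begin{equation}\label{eq:corr}
|\E\Tr(QV^nQV^{-n})|\le C_n|W|(\gamma+\Lambda^{1/2}).
\end{equation}
Let $\partial_J$ be the derivative with respect to the angle of the phase on $J$,
so that $\partial_JV=i1_JV$. The Poincar\'e inequality on the torus states that
$\E|f|^2\le\E|\nabla f|^2$ if $\E f=0$.

First let $f$ be an entry of $RV^{n-1}$, $n\ge2$, in the block $AB$. Then $f^2$ has
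mean zero, and the inequality applied to $f^2$ gives $\E|f|^4\le16\,\E|\nabla f|^4$.
The matrices $b^{(j)}_{AB}=\|(V^j)_{AB}\|_2^2/2$ are doubly stochastic, and
$|\nabla f|^2\le C_n\sum_{0<j<n}(b^{(j)}b^{(n-j)})_{AB}$. By induction on $n$,
\[
\E\|b^{(n)}\|_2^2\le C_n\|b^{(1)}\|_2^2\le C_n|W|\Lambda^2 .
\]
Next let $X$ be a fixed matrix with $\|X\|\le2$, and let $n\ge1$. The entries of
$XV^n$ have mean zero, so
\begin{equation}\label{eq:diag}
\E\sum_J\|(XV^n)_{JJ}\|_2^2
\le C_n\sum_{j<n}\E\sum_{J,B}\|(XV^j)_{JB}\|_2^2\,b^{(n-j)}_{BJ}
\le C_n|W|\Lambda,
\end{equation}
by Cauchy--Schwarz and the previous bound.

Since $Q$ commutes with $D$, the trace in (\ref{eq:corr}) equals
$\Tr(R^*QR\,V^{n-1}QV^{1-n})$. Split $R^*QR=\cB^*(Q)+X$, where $X$ has vanishing
diagonal blocks. As $Q$ is traceless, the first part contributes at most
$\gamma|W|$. The second part contributes nothing for $n=1$. For $n\ge2$ put
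$F=RV^{n-2}QV^{2-n}R^*$. The matrix $D^*X1_J$ does not depend on the phase of $J$,
and integration by parts in this phase gives
\[
\E\Tr(XDFD^*)=i\sum_J\E\Tr\bigl(1_JD(\partial_JF)D^*X1_J\bigr).
\]
Each of the $2(n-2)$ terms of $\partial_JF$ produces the trace of a product of two
$JJ$--blocks. One of them is bounded, and the other is $(V^j)_{JJ}$ or the adjoint
of $(XV^j)_{JJ}$, with $j\ge1$. Equation (\ref{eq:diag}) and Cauchy--Schwarz now
give (\ref{eq:corr}).

\medskip\noindent\underline{Transfer to the full graph}:
For $|\lambda|=1$ let $R(\lambda)$ be the matrix (\ref{eq:R}) with $D$ replaced by
$D/\lambda$. It has the same distribution as $R$. For an integer $t$ put
\[
V(\lambda)=R(\lambda)D_W/\lambda,\qquad
Y(\lambda)=\frac1t\sum_{n=0}^{t-1}V(\lambda)^{-n}QV(\lambda)^n .
\]
Interchanging $R$ and $D_W$ does not change the trace in (\ref{eq:corr}), so
\begin{equation}\label{eq:Y}
\E\|Y(\lambda)\|_2^2/|W|\le1/t+C_t\,\E(\gamma+\Lambda^{1/2}).
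\end{equation}
Eliminating the components outside $W$ shows that, for any vector $\psi$,
\[
(1-V(\lambda))1_W\psi=\Gamma(\lambda)(1-U/\lambda)\psi,\qquad
\Gamma(\lambda)=1_W+S_{Wc}D_c(\lambda-S_{cc}D_c)^{-1}1_c .
\]
For a unit vector $e$ supported outside $W$, unitarity gives
$\sum_{n\ge0}\|S_{Wc}D_c(S_{cc}D_c)^ne\|^2\le1$. Parseval's identity in $\lambda$
and rotation invariance then imply $\E\|\Gamma(\lambda)\|_2^2\le N$. Neither $Y$
nor $\Gamma$ changes under a common rotation of the phases on $W$. They are
undefined at finitely many $\lambda$, but by (\ref{eq:average}) these are almost
surely not eigenvalues with $1_W\psi_\alpha\ne0$.

Let $\lambda_\alpha,\lambda_\beta\in I$ with $1_W\psi_\alpha\ne0$. Then
$1_W\psi_\alpha$ is fixed by $V(\lambda_\alpha)$, while $1_W\psi_\beta$ is moved by
at most $C\|\Gamma(\lambda_\alpha)\|/N$. Therefore
\[
|\langle\psi_\alpha,Q\psi_\beta\rangle|
\le\|Y(\lambda_\alpha)\psi_\alpha\|\,\|1_W\psi_\beta\|
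+\frac{Ct}N\|\Gamma(\lambda_\alpha)\|\,\|1_W\psi_\alpha\| .
\]
Equations (\ref{eq:average}) and (\ref{eq:count}) give, with sums over eigenvalues
in $I$,
\begin{gather*}
\E\sum_\alpha\|Y(\lambda_\alpha)\psi_\alpha\|^2=|I|\,\E\|Y\|_2^2,\qquad
\E\,n_I^2\sum_\beta\|1_W\psi_\beta\|^2\le C|W||I|,\\
\E\sum_\alpha\|\Gamma(\lambda_\alpha)\|^2\|1_W\psi_\alpha\|^2\le N|W||I| .
\end{gather*}
Sum over $\alpha,\beta$, use Cauchy--Schwarz, and recall that $|W|=2^{d+3}$. The
result is
\[
\E\|\Sigma(u)-\Sigma(u')\|\le C\bigl(\E\|Y\|_2^2/|W|\bigr)^{1/2}+Ct\,2^{-d/2}.
\]
By (\ref{eq:Y}) and Proposition 1 this tends to zero as $k$, then $d$, and then $t$
tend to infinity. Proposition 2 follows.

\subsection{Gaussian amplitudes}

\claim{Proposition 3}{For every $\rho\ge1$, in probability as $k\to\infty$,
\[
\sup_{\psi\in\cE,\ \|\psi\|\le\rho}\;
\Bigl|\frac1N\sum_v e^{i\sqrt N\Re\psi(v)}-e^{-\|\psi\|^2/4}\Bigr|
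\longrightarrow0 .
\]}

At a randomly chosen vertex, the amplitudes $\sqrt N\psi_\alpha(v)$ with
$\lambda_\alpha\in I$ thus become independent standard complex Gaussians. This
holds conditionally on $U$.

Fix $0<\eta<1$, an even $d$ and an integer $r$. To a word $u$ of length $k-rd$
attach the layers
\[
\Omega_t(u)=\{xuy:\ |x|=rd-t,\ |y|=t\},\qquad0\le t\le rd .
\]
For $t<rd$ the matrix $U$ maps the vectors on $\Omega_t$ unitarily onto those on
$\Omega_{t+1}$, using only the phases on $\Omega_t$. For fixed $t$ the layers
partition the graph as $u$ varies. All vertices attached to $u$ lie in different
bonds, unless $u$ has a bounded period or is a palindrome up to boundedly many
digits. Such $u$ form a fraction $o(1)$.

Take an input $f$ on $\Omega_0(u)$ and put $f_j=U^{jd}f$. For $j<r$ the layer
$\Omega_{jd}$ consists of $2^{(r-1)d}$ cells. The $2^d$ vertices of a cell feed
$2^d$ vertices of $\Omega_{(j+1)d}$, with one path for each pair, and different
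cells use different phases. Given the earlier phases, the mean of
$\exp(i\Re f_{j+1}(a))$ at a vertex $a$ fed by the cell $g$ is
\[
h_g(f_j)=\prod_{v\in g}{\rm J}_0\bigl(2^{-d/2}|f_j(v)|\bigr),
\]
with ${\rm J}_0$ the Bessel function. Consider
\[
\Delta_u(f)=\frac1r\sum_{j<r}\Bigl[\bigl\langle e^{i\Re f_{j+1}(a)}\bigr\rangle_a
-\bigl\langle h_g(f_j)\bigr\rangle_g\Bigr],
\]
where the averages run over the vertices and cells of the respective layers. This
is an average of $r2^{(r-1)d}$ bounded martingale differences. By Azuma's
inequality, $|\Delta_u(f)|>\eta$ has probability at most
$4\exp(-c\eta^2r2^{(r-1)d})$.

The function $\Delta_u$ is $2$--Lipschitz in the root mean square norm of $f$. The
ball of radius $\rho/\eta$ in this norm has an $\eta$--net of at most
$(3\rho/\eta^2)^{2\cdot2^{rd}}$ points. Choose $r$ large in terms of $d,\eta,\rho$.
A union bound then shows that, with probability at least $1-\eta$,
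$|\Delta_u(f)|\le3\eta$ for {\em all} inputs in the ball. In particular the input
may depend on the phases.

Apply this to the restriction of $\phi=\sqrt N\psi$ to $\Omega_0(u)$. It lies in
the ball for all but a fraction $\eta^2$ of the $u$, so
\begin{equation}\label{eq:net}
\E\sup_\psi\langle|\Delta_u|\rangle_u\le C\eta+o(1).
\end{equation}
Here $f_j$ is the restriction of $U^{jd}\phi$ to $\Omega_{jd}(u)$, and
$\|U^{jd}\psi-\psi\|=O(1/N)$. After averaging over $u$, the first term of
$\Delta_u$ is therefore $N^{-1}\sum_ve^{i\Re\phi(v)}+o(1)$, and the second is the
average of $h_g(\phi)$ over all cells of the graph, up to $o(1)$.

Finally put $a_v=2^{-d/2}|\phi(v)|$. The sum of $a_v^2$ over a cell is $p_d$, and
\[
|h_g(\phi)-e^{-p_d/4}|\le C\sum_{v\in g}a_v^2\min(1,a_v^2).
\]
One has $a_v^2\le2^{-d/2}p_{d/2}$, evaluated at the smaller cell containing $v$.
The average of the right hand side over $g$ is hence at most
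\[
C\bigl\langle p_{d/2}\min(1,2^{-d/2}p_{d/2})\bigr\rangle
\le C\rho^42^{-d/2}+C\bigl\langle\,|p_{d/2}-\|\psi\|^2|\,\bigr\rangle .
\]
By Proposition 2, $\E\sup_\psi|\langle h_g(\phi)\rangle_g-e^{-\|\psi\|^2/4}|$ is at
most $\eta+o(1)$ once $d$ is large. Together with (\ref{eq:net}) this proves
Proposition 3.

\section{Spectral statistics}\label{sec:loop}

\subsection{The loop equations}

I will use the case $\beta=1$ of the bulk characterisation theorem of Bourgade and
Huang (2026). Let $s$ be a random Nevanlinna function whose measure is a locally
finite point configuration, extended by $s(z^*)=s(z)^*$, and suppose that $s(z)$
has moments of all orders. Write $s_j=s(z_j)$. If
\begin{equation}\label{eq:loop}
\E\Bigl[(s_1'+s_1^2+1)\prod_{j=2}^ps_j
+2\sum_{j=2}^p\partial_{z_j}\Bigl(\frac{s_1-s_j}{z_1-z_j}\Bigr)
\prod_{l\ne1,j}s_l\Bigr]=0
\end{equation}
for all $p\ge1$ and all non-real $z_1,\ldots,z_p$, then the configuration is
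${\rm Sine}_1$ with density $1/\pi$.

Put $\zeta=e^{2iz/N}$ and
\[
G(z)=i\,\frac{1+\zeta U^{-1}}{1-\zeta U^{-1}}
=\sum_\alpha\cot\frac{x_\alpha-z}N\;\psi_\alpha\psi_\alpha^*,\qquad
s_N(z)=\frac1N\Tr G(z).
\]
Then $s_N$ is a Nevanlinna function with measure $\Xi_N$, and $G=i$ at $\zeta=0$.

Two classical inequalities apply to an analytic function $f$ in the unit disc with
$f(0)=0$ (Katznelson (2004), chapter III). On each circle about the origin, the set
$\{|f|>\eta\}$ has measure at most $C\eta^{-1}\int|\Im f|$ (Kolmogorov), and
$\int|f|^p\le C_p\int|\Im f|^p$ for $1<p<\infty$ (M.~Riesz). By rotation invariance
of the ensemble, circle averages may be replaced by expectations at fixed $z$. The
moments of $\Im s_N(z)$ are bounded by (\ref{eq:count}), and hence so are those of
$s_N(z)$. Pass to a subsequence along which $(\Xi_N,s_N)$ converges in distribution
to some $(\Xi,s)$. The limit is translation invariant, has density $1/\pi$, and has
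moments of all orders. It remains to verify (\ref{eq:loop}).

\medskip\noindent\underline{The spectral measure of a bond}:
The antiunitary involution $(\Theta\psi)(v)=D_v^*\psi(\bar v)^*$ satisfies
$\Theta U\Theta=U^{-1}$. The eigenvectors can therefore be chosen with
$\Theta\psi_\alpha=\psi_\alpha$. Choose a vertex $v\ne\bar v$ uniformly and let
$B=\{v,\bar v\}$. After conjugation by a diagonal unitary matrix, the block
$G_{BB}(z)$ becomes
\[
H_N(z)=\frac1N\sum_\alpha\cot\frac{x_\alpha-z}N\;M_\alpha,\qquad
M_\alpha=\begin{pmatrix}|a_\alpha|^2&a_\alpha^2\\
a_\alpha^{*2}&|a_\alpha|^2\end{pmatrix},\quad a_\alpha=\sqrt N\psi_\alpha(v).
\]
By Proposition 3, the marks $a_x$ of the points $x\in\Xi_N$ converge, jointly with
$(\Xi_N,s_N)$, to standard complex Gaussians which are independent given $s$. I
claim that $H_N$ converges jointly to
\begin{equation}\label{eq:H}
H(z)=s(z)+\sum_{x\in\Xi}\frac{M_x-1}{x-z}.
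\end{equation}
The series has independent centred terms given $s$. Since
$\sum_x|x-z|^{-2}\le\Im s(z)/\Im z$, it converges and has moments of all orders.

To prove the claim, note that the sum of $|a_x|^2$ over an interval has mean equal
to its length divided by $\pi$, both at finite $N$ and in the limit. These sums are
therefore uniformly integrable. The same fact bounds the tails of all series whose
kernel is $O(x^{-2})$. Hence $H_N'$ and the differences $H_N(z)-H_N(iy)$ converge to
the values given by (\ref{eq:H}), and
\[
\lim_{N\to\infty}\E\|\Im(H_N-s_N)(iy)\|_2
=\E\Bigl\|\sum_x\frac{y\,(M_x-1)}{x^2+y^2}\Bigr\|_2\le Cy^{-1/2}.
\]
The matrix $G_{BB}-s_N$ vanishes at $\zeta=0$. Kolmogorov's inequality, applied to
its quadratic forms, shows that $(H_N-s_N)(iy)\to0$ in probability as $N$ and then
$y$ tend to infinity. The series in (\ref{eq:H}) also tends to zero at $z=iy$,
$y\to\infty$. This fixes the additive constant and proves the claim.

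A Gaussian integral gives $\E[\Tr(M_x-1)]^2=4$ and $\E\Tr[(M_x-1)^2]=6$, so
\begin{align}
\E\bigl[\Tr H^2(z)\mid s\bigr]&=2s(z)^2+6s'(z),\nonumber\\
\E\bigl[\Tr H(z_1)\Tr H(z_j)\mid s\bigr]&=4s_1s_j+4\,\frac{s_1-s_j}{z_1-z_j}.
\label{eq:wick}
\end{align}

\medskip\noindent\underline{Rotating one phase}:
Replace $U$ by $Ue^{it1_B}$. The resolvent identity and first order perturbation
theory give
\[
2\partial_tG_{BB}=-(G_{BB}^2+1),\qquad2\partial_ts_N=-\Tr G_{BB}' .
\]
Any smooth function of $U$ has a $t$--derivative of mean zero. Apply this to
\[
\chi\bigl(\|G_{BB}(z_1)\|_2^2/L\bigr)\,\Tr G_{BB}(z_1)\prod_{j=2}^ps_N(z_j),
\]
where $\chi$ is smooth, compactly supported, and equal to one near zero. The
derivative is unaffected by the conjugation leading to $H_N$. On the support of
$\chi$, Harnack's inequality for $\Im H_N$ bounds the derivatives $H_N'(z_j)$ in
terms of $L$. One may therefore let $N\to\infty$, using the moment bounds for
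$s_N$. Then let $L\to\infty$, using the moments of (\ref{eq:H}). The result is
\[
\E\Bigl[\bigl(\Tr H^2(z_1)+2\bigr)\prod_{j=2}^ps_j
+\sum_{j=2}^p\Tr H(z_1)\Tr H'(z_j)\prod_{l\ne1,j}s_l\Bigr]=0 .
\]
Insert (\ref{eq:wick}) and subtract four times the identity
$\sum_{j=1}^p\E[s_j'\prod_{l\ne j}s_l]=0$, which expresses translation invariance.
What remains is twice the equation (\ref{eq:loop}).

Every subsequential limit of $\Xi_N$ is thus ${\rm Sine}_1$. The correlation
functions converge because the moments of $n_I$ are bounded. This proves part (a)
of the Theorem.

\subsection{The form factor}

Let $f$ be even, smooth and compactly supported away from zero, and put
$F(x)=\int f(\tau)e^{2i\tau x}d\tau$. By Poisson summation,
\[
X_N=\frac1N\sum_{n\in\mathbb Z}f(n/N)K(n)
=\frac1N\sum_{\alpha=1}^N\sum_{x\in\Xi_N}F(x_\alpha-x).
\]
Take a continuous $\chi\ge0$ with compact support and integral one, and define
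\[
\Phi_L(\Xi)=\frac\pi L\sum_{x,x'\in\Xi}\chi(x/L)F(x-x').
\]
For ${\rm Sine}_1$ the mean of $\Phi_L$ is
$\mu=\int f(\tau)K_{\rm GOE}(|\tau|)\,d\tau$. Its variance tends to zero as
$L\to\infty$, since the correlation functions are bounded and factorise at large
separation (Mehta (2004)).

Now $X_N$ is the average of $\Phi_L$ over all translates of $\Xi_N$, so
$\E|X_N-\mu|\le\E|\Phi_L(\Xi_N)-\mu|$. Let $N\to\infty$, using part (a) and the
moment bounds, and then let $L\to\infty$. This gives $\E|X_N-\mu|\to0$. As
$K(n)\ge0$, part (b) follows by enclosing the indicator function of
$\{\tau\le|\tau'|\le\tau+\Delta\tau\}$ between two such functions $f$.

\section{Conclusions}

De Bruijn graphs with time reversal symmetry have been shown to obey GOE statistics
on the scale of the mean level spacing. The exponentially large contributions to
Tanner's periodic orbit sum therefore cancel to leave the GOE form factor, at every
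$\tau>0$ and after an arbitrarily short average in $\tau$. The same limit holds for
a typical individual matrix.

The directed structure of the graph was used twice. It allows the first return
matrix to be controlled for all phases at once, and it provides long stretches in
which few inputs pass through many independent phases. Time reversal symmetry then
determines the ensemble in the last step, where the two amplitudes on a bond are
complex conjugate up to a phase.

The proof gives no rate of convergence and needs very large $k$. It also does not
give the limit of $\E K(n)$ at a single $n$ of order $N$. Removing the average over
$\Delta\tau$ would require quantitative control of correlations between distant
eigenphases.

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=0pt}
\item Backhausz \'A and Szegedy B 2019 {\em Ann.\ Probab.} {\bf47} 1677
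\item Berkolaiko G and Gnutzmann S 2026 arXiv:2604.12690
\item Berkolaiko G, Keating J P and Smilansky U 2007 {\em Commun.\ Math.\ Phys.} {\bf273} 137
\item Berkolaiko G, Schanz H and Whitney R S 2003 {\em J.\ Phys.\ A} {\bf36} 8373
\item Bohigas O, Giannoni M J and Schmit C 1984 {\em Phys.\ Rev.\ Lett.} {\bf52} 1
\item Bourgade P and Huang J 2026 Loop equations characterize random matrix statistics, arXiv:2607.07617
\item Cohen M B, Kelner J, Kyng R, Peebles J, Peng R, Rao A B and Sidford A 2018 arXiv:1811.10722
\item Combes J-M, Germinet F and Klein A 2009 {\em J.\ Stat.\ Phys.} {\bf135} 201
\item Fine N J and Wilf H S 1965 {\em Proc.\ Amer.\ Math.\ Soc.} {\bf16} 109
\item Gnutzmann S and Altland A 2004 {\em Phys.\ Rev.\ Lett.} {\bf93} 194101
\item Gutkin B and Osipov V Al 2013 {\em Nonlinearity} {\bf26} 177
\item Harrison J M and Hudgins T 2022 Complete dynamical evaluation of the characteristic polynomial of binary quantum graphs, {\em J.\ Phys.\ A} {\bf55}, arXiv:2011.05213
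\item He Y, Huang J and Wang X 2026 arXiv:2610.08127
\item Katznelson Y 2004 {\em An Introduction to Harmonic Analysis} 3rd edn (Cambridge University Press)
\item Kottos T and Smilansky U 1997 {\em Phys.\ Rev.\ Lett.} {\bf79} 4794
\item Kyng R and Sachdeva S 2016 arXiv:1605.02353
\item Linial N 1992 {\em SIAM J.\ Comput.} {\bf21} 193
\item Maltsev A and Osman M 2026 arXiv:2607.02356
\item Mehta M L 2004 {\em Random Matrices} 3rd edn (Elsevier)
\item Najnudel J and Vir\'ag B 2021 The bead process for beta ensembles, {\em Probab.\ Theory Relat.\ Fields} {\bf179}, arXiv:1904.00848
\item OpenAI 2026a GOE bulk universality for fixed-degree random regular graphs, preprint, github.com/openai/math
\item OpenAI 2026b Fixed-energy universality for weak Anderson disorder on random regular graphs, preprint, github.com/openai/math
\item Pluha\v{r} Z and Weidenm\"uller H A 2014 {\em Phys.\ Rev.\ Lett.} {\bf112} 144102
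\item Tanner G 2000 Spectral statistics for unitary transfer matrices of binary graphs, {\em J.\ Phys.\ A} {\bf33} 3567
\item Tanner G 2001 {\em J.\ Phys.\ A} {\bf34} 8485
\item Tropp J A 2011a {\em Electron.\ Commun.\ Probab.} {\bf16} 262
\item Tropp J A 2011b {\em Adv.\ Adapt.\ Data Anal.} {\bf3} 115
\item Yang F and Yin J 2026 arXiv:2612.36895
\end{list}

\appendix
\section{The initial set of open bonds}

The Lemma of section~\ref{sec:close} is proved here. I will use the theorem of Fine
and Wilf (1965): a word of length at least $p+p'$ with periods $p$ and $p'$ also has
period $\gcd(p,p')$.

\medskip\noindent\underline{Selecting positions}:
Let $h\in\{\ell^2,\ell^2+1\}$ have the parity of $k$. In a two-sided binary
sequence, a {\em position} $p$ is the centre of a window $w_p$ of $h$ consecutive
digits. Its label $\nu(p)$ is the smaller of the integers with binary expansions
$w_p$ and $\bar w_p$. Two different positions are {\em neighbours} if their distance
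is at most $\ell$. A position is {\em eligible} if its window is not a palindrome
and its label differs from those of all its neighbours.

Give an eligible $p$ the colour $(n,\nu(p)\bmod n)$, where $n$ is the least
positive integer dividing none of the differences $\nu(p)-\nu(p')$ with $p'$ a
neighbour. Eligible neighbours have different colours. The product of the
differences has modulus at most $2^{2\ell h}$ and is divisible by
${\rm lcm}(1,\ldots,n-1)\ge2^{n-2}$. So $n\le2\ell h+2$, and there are $O(\ell^6)$
colours.

All words of a cell have the same central window. Consider the central windows of
$g(u)$ and $g(u')$ and their reversals. For all but a fraction $o(1)$ of the pairs,
these four words are distinct, and none overlaps itself or another at a shift
between $1$ and $\ell$. Positions carrying one of them are then eligible and are
never neighbours. Give these positions an extra colour, ranked first.

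Go through the colours in order, and {\em select} a position if none of its
neighbours has been selected. The rule commutes with shifts and reflections, and
depends only on digits within distance $O(\ell^7)=o(k)$. Let $W_0$ be the set of
vertices whose central position is selected. It is closed under reversal, contains
no palindrome, and contains the two cells, whose vertices lie in different bonds.
The selection has two properties.
\begin{itemize}
\item[(i)] Selected positions are more than $\ell$ apart.
\item[(ii)] The digits in an interval whose interior contains no selected position
have a period of at most $5\ell$.
\end{itemize}
The first is clear, and the second is trivial for intervals of at most $5\ell$
digits. In a longer interval, all positions further than $\ell$ from the ends are
ineligible. At an ineligible $p$, either $w_p$ has a period of at most $\ell$, or
$w_p=\bar w_{p'}$ with $|p'-p|\le\ell$. If both $p$ and $p+\ell+1$ are of the second
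kind, the two reflections compose to a shift of length between $2$ and $4\ell+2$.
So whenever both are ineligible, the $\lfloor h/2\rfloor$ digits around $p$ have a
period of at most $5\ell$. These stretches cover the interval, and the Fine--Wilf
theorem joins them into one periodic word.

\medskip\noindent\underline{First return walks}:
A step on the graph appends a digit and moves the centre one place to the right. By
(ii), the number of walks of length $n$ which avoid $W_0$ is bounded independently
of $n$. The series for the inverse in (\ref{eq:R}) therefore converges for all
phases.

Call $v\in W_0$ {\em regular} if there is a selected position within distance $k/3$
to the right of its centre. This can be read off from $v$, and all walks from a
regular $v$ first return to $W_0$ at the same time $n(v)\le k/3$. For irregular $v$,
(ii) and the Fine--Wilf theorem show that $v$ determines the digits up to the centre
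of the endpoint. In either case there is at most one first return walk of a given
length from $v$ to a given $a$.

Let $P_{av}$ be the probability that the classical walk from $v$, which appends
independent uniform digits, first returns at $a$. The matrix $P$ is doubly
stochastic. Summing a geometric series over the lengths, which exceed $\ell$ by (i),
gives
\begin{equation}\label{eq:RP}
|R_{av}|^2\le12P_{av}\le12\cdot2^{-\ell},\qquad
|R_{av}|^2=P_{av}\quad\text{for regular }v .
\end{equation}
This is the required bound on $\Lambda$. Whether the return occurs at time $n$
depends only on digits up to $o(k)$ beyond the centre of the endpoint. Hence:
\begin{itemize}
\item[(iii)] The last $\ell$ digits of the classical endpoint are uniformly
distributed. For irregular $v$ this is true of the last $\lfloor k/3\rfloor$ digits.
\end{itemize}

\medskip\noindent\underline{Comparison with the classical walk}:
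Let $\cB^{cl}$ act as $P$ on diagonal matrices and annihilate off-diagonal entries.
Let $T^{cl}=(|S_{av}|^2)$. Define $\mathcal Z$ to be the identity on off-diagonal
entries, and the compression of $\sum_{n<k}(T^{cl})^n$ to $W_0$ on diagonal ones.
All entries of $(T^{cl})^k$ equal $1/N$, so this sum inverts $1-T^{cl}$ on vectors
of mean zero. Eliminating the vertices outside $W_0$ shows that
$(1-\cB^{cl})\mathcal Z=1$ on traceless matrices.

Put $\Delta=\cB-\cB^{cl}$. In the entrywise $\ell^1$ and $\ell^\infty$ norms, the
operator $\mathcal Z$ has norm at most $k$, and $\Delta$ has norm at most $3$. The
image under $\cB$ of a matrix unit $e_{vv'}$, $v'\in\{v,\bar v\}$, has the entries
$R_{av}R_{a'v'}^*$, $a'\in\{a,\bar a\}$. Write $\Delta=\Delta_1+\Delta_2$, where
$\Delta_2$ acts on the units with both $v$ and $v'$ irregular and $\Delta_1$ on the
others.

To bound $\Delta_1$ one may assume by symmetry that $v'$ is regular. There are three
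kinds of entries.
\begin{itemize}
\item If $a'=\bar a$, the first $\ell$ digits of $a'$, and so the last $\ell$ digits
of $a$, are fixed by $v'$. By (iii), (\ref{eq:RP}) and Cauchy--Schwarz, the moduli
of these entries add up to $O(2^{-\ell/2})$.
\item If $a'=a$ and $v'=v$, the entry is cancelled by $\cB^{cl}$.
\item If $a'=a$ and $v'=\bar v$, the entry vanishes. Indeed, the nearest selected
position to the left of the centre of $a$ lies at distance $n(v')$ and can be read
off from $a$. Its window would be the central window of both $v$ and $\bar v$, and
hence a palindrome.
\end{itemize}
Thus $\Delta_1$ has $\ell^1$ norm $O(2^{-\ell/2})$.

The entry $(a,a')$ of $\Delta_2e_{vv'}$ is bounded by $C(P_{av}+P_{a'v'})$. The
$\ell^1$ norm of $\Delta_2\mathcal Z\Delta_2$ is therefore at most $Ck$ times the
largest probability that a classical walk from an irregular vertex is at an
irregular vertex a given number $n<k$ of steps after its first return. By (ii), this
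event requires the $\lfloor k/3\rfloor$ digits following the centre to have a period
of at most $5\ell$. By (iii), at least $k/6-3$ consecutive ones among them are
uniformly distributed. The norm is hence at most $2^{-k/7}$ for large $k$.

It follows that $(\Delta\mathcal Z)^2$ has $\ell^1$ norm $O(k^22^{-\ell/2})$ and
$\ell^\infty$ norm at most $9k^2$. By interpolation
$\|(\Delta\mathcal Z)^2\|\le1/2$ for large $k$. The range of $\Delta$ is traceless,
and on traceless matrices $(1-\cB)\mathcal Z=1-\Delta\mathcal Z$. So $\cG$ exists and
\[
\cG=\Pi\,\mathcal Z\,(1+\Delta\mathcal Z)\bigl(1-(\Delta\mathcal Z)^2\bigr)^{-1}\Pi .
\]
Its norm is $O(k^2)$, which completes the proof of the Lemma.

\end{document}
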